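\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Solvability of the vortex sheet problem]{On the solvability of the vortex sheet problem with vanishing strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the smooth closed vortex sheets in the plane through which there passes a smooth solution of the Birkhoff--Rott equation. The strength may change sign and may vanish on an arbitrary closed set. A solution exists on a time interval $(-T,T)$ if and only if the curve and the strength are analytic, with uniform bounds, on complex discs whose radius is proportional to the local strength. Smooth solutions are unique, and they are analytic in time at interior times. We also prove that the condition is sufficient in every dimension. This yields smooth non-analytic sheets and sheets with free edges, and it answers, for smooth sheets, a question of S.~Wu about strengths that are not bounded away from zero.
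\end{abstract}
\maketitle

\noindent{\em Keywords\/}: Euler equations, vortex sheets, Birkhoff--Rott equation, analyticity

\noindent{\em Mathematics Subject Classification\/}: 35Q31, 76B47, 35A10, 35A20

\section{Introduction}
In this paper, we determine which smooth vortex sheets in the plane can be evolved, forward and backward in time, by the incompressible Euler equations. We make no assumption on the zeros of the strength.

The problem goes back to Birkhoff~\cite{Bir}, and its main feature is the Kelvin--Helmholtz instability. Sulem, Sulem, Bardos, and Frisch~\cite{SSBF} proved local existence for analytic data in two and three dimensions; see~\cite{CCG} for closed curves. Duchon and Robert~\cite{DR} and Caflisch and Orellana~\cite{CO} then constructed analytic sheets that lose their regularity in finite time. The problem is ill-posed in Sobolev spaces~\cite{CO,Ebi}, and analytic data remain the setting of recent work, such as the desingularization theorem of~\cite{EFM}.

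In the opposite direction, Lebeau~\cite{Leb} proved that a closed planar sheet of class $C^{1,\alpha}$ whose strength is bounded away from zero and infinity is analytic at interior times. Wu~\cite{Wu02,Wu06} obtained a local result for a class of chord-arc curves under the same assumption on the strength, and Kamotski and Lebeau~\cite{KL} treated fluids of different densities. We refer to~\cite{BL} for a survey. Much rougher data admit weak solutions of the Euler equations, by the theorem of Delort~\cite{Del} for vorticity of one sign and by~\cite{MS,Li,DW} without the sign condition. These results do not assert that the vorticity stays on a curve.

Thus, for a strength without zeros, analyticity is necessary and sufficient for a smooth sheet to exist on an open time interval. The necessity comes from the ellipticity of the Birkhoff--Rott equation in space and time, which is lost where the strength vanishes. Among the open questions in~\cite[Section~4]{Wu02}, Wu asked what happens when the strength is not bounded away from zero and infinity. Zeros are often unavoidable. A closed planar sheet of finite energy has zero circulation, so its strength vanishes somewhere. In three dimensions, the same is true of every sheet diffeomorphic to a sphere. Moreover, a smooth strength that vanishes beyond a free edge is never analytic.

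We settle the case of vanishing strength for smooth closed sheets. Let $J$ be the jump of the velocity. We prove that, in the plane, a smooth solution exists on some interval $(-T,T)$ exactly when the datum is uniformly analytic at the scale $|J(p)|$ around each point~$p$. Near a simple zero, this means analyticity in two opposite sectors. Near a zero of higher order the sectors become cusps, and on the interior of the zero set nothing is required. Analyticity is therefore not necessary, while analyticity on the set $\{J\neq0\}$ turns out not to be sufficient. We also prove uniqueness in the plane, and existence in all dimensions.

We now describe the proofs. Since the zero set is arbitrary, we do not work on a complex neighborhood of the sheet. Instead, we compose the solution with a family of diffeomorphisms $\psi_\tau$, which move a point $p$ by a distance of order $|\tau||J(p)|$, and we complexify the parameter~$\tau$. The Birkhoff--Rott operator commutes with reparametrizations, so its nonlocal character causes no difficulty. The main estimate, Proposition~\ref{P:BR}, shows that this operator loses a derivative only in the combination $J\nabla$, which is equivalent to a derivative in~$\tau$. The constant in front of the loss does not depend on the order of the estimate, and this gives one existence time for all derivatives. For the necessity, we prove that the linearized planar operator controls both $\partial_t$ and $J\nabla$, regardless of the sign of the strength. We then apply the analytic implicit function theorem, using a left inverse of this operator.

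Several of the tools come from earlier work. Cauchy--Kowalevskaya arguments for the Euler equations on complex domains whose width decreases linearly to zero appear in~\cite{SC} and, combined with finite regularity outside the domain, in~\cite{KLS}. Our iteration uses weighted norms of the type found in~\cite{Wal,Asa}. Deducing analyticity from the implicit function theorem is the parameter trick of~\cite{Ang,EPS}, and the uniqueness proof uses the logarithmic convexity method of~\cite{AN}. For the Muskat equation, Shi~\cite{Shi} proved, under additional conditions, that sufficiently smooth solutions are analytic in a region that degenerates at the turnover points. This is the closest analog of our necessity result known to us.

\section{The set up and the main results}
Let $n\geq2$ and $d=n-1$. A \emph{datum} is a pair $(S,J)$, where $S\subset\R^n$ is a compact, connected, embedded $C^\infty$ hypersurface without boundary, and $J$ is a smooth tangent vector field whose dual form $\eta=\sum_l J_l\,dx_l|_S$ is closed. With $\nu$ the outward normal and $K(x)=x/(|\mathbb S^{d}|\,|x|^n)$, the associated velocity is
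\[
 u(x)=\int_S\Bigl(\bigl(K(x-p')\cdot\nu\bigr)J-\bigl(K(x-p')\cdot J\bigr)\nu\Bigr)\,dS(p').
\]
It is divergence-free, irrotational off $S$, and smooth up to $S$ from both sides. Its jump is $J$, and the mean of its two traces is the principal value of the integral.

Let $\omega_{ij}=\iota_{e_j}\iota_{e_i}(dx_1\wedge\dots\wedge dx_n)$, so that $\eta\wedge\omega_{ij}=(\nu_iJ_j-\nu_jJ_i)\,dS$ on~$S$. The Birkhoff--Rott equation for $X(t)\colon S\to\R^n$ reads
\begin{equation}\label{BR}
 \partial_tX=B(X,\eta),\qquad X(0)=\id,
\end{equation}
where
\[
 B_j(X,\eta)(p)=\sum_i\pv\int_SK_i\bigl(X(p)-X(p')\bigr)\,(\eta\wedge X^*\omega_{ij})(p').
\]
A \emph{smooth solution} is a solution that is $C^\infty$ in $(t,p)$ and such that every $X(t)$ is an embedding. Its datum at time $t$ consists of $X(t,S)$ and of the vector field dual to the push-forward of~$\eta$.

The velocity $u$ of these data is a weak solution of the Euler equations. Indeed, since the sheet moves with the normal velocity of the fluid, $f=\partial_tu+\dv(u\otimes u)$ has no singular part. Locally on each side, $u=\nabla\phi$ and $f=\nabla(\partial_t\phi+|\nabla\phi|^2/2)$. The jump of $\partial_t\phi+|\nabla\phi|^2/2$ equals $\partial_t([\phi]\circ X)$, whose differential is $\partial_t\eta=0$. Hence the tangential part of $f$ is continuous, and $f$ is a gradient in~$\R^n$. For the equivalence of the two descriptions in the plane, see~\cite{LNS,CCG}.

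If $n=2$, we identify $\R^2$ with $\CC$, parametrize $S$ counterclockwise by $\alpha\in\TT=\R/2\pi\mathbb Z$, and write $\eta=\gamma(\alpha)\,d\alpha$. Then $|J|=|\gamma|/|z_\alpha|$, and \eqref{BR} takes the familiar form
\begin{equation}\label{BR2}
 \partial_t\bar z(t,\alpha)=\frac1{2\pi i}\pv\int_\TT\frac{\gamma(\alpha')\,d\alpha'}{z(t,\alpha)-z(t,\alpha')}.
\end{equation}

\begin{definition}\label{D:adm}
A datum $(S,J)$ is \emph{admissible} if there is a constant $C_0$ with the following property. For every $p\in S$ with $J(p)\ne0$, there are holomorphic maps $x_p$ and $j_p$ from the unit ball of $\CC^d$ to $\CC^n$ such that
\begin{enumerate}
\item $x_p(0)=p$, and for real $\xi$ we have $x_p(\xi)\in S$ and $j_p(\xi)=J(x_p(\xi))$;
\item $|x_p-p|+|j_p|\leq C_0|J(p)|$ on the unit ball;
\item $|dx_p(0)\xi|\geq C_0^{-1}|J(p)|\,|\xi|$ for $\xi\in\R^d$.
\end{enumerate}
\end{definition}

In other words, after magnification by $1/|J(p)|$ around $p$, the sheet and the jump are analytic uniformly in~$p$. Analytic data are admissible, and the two notions coincide if $J$ has no zeros. Our main result is the following.

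\begin{theorem}\label{T:main}
Let $n=2$, and let $(S,J)$ be any datum. Then \eqref{BR} has a smooth solution on $(-T,T)$ for some $T>0$ if and only if $(S,J)$ is admissible.

On any time interval containing $0$, possibly as an endpoint, there is at most one smooth solution. At every interior time, a smooth solution is real analytic in $t$ with values in $C^k(S)$ for all $k$, and its datum is admissible.
\end{theorem}

In particular, a smooth solution on $[0,T]$ can be continued smoothly past $T$ exactly when its datum at time $T$ is admissible. The existence part holds in all dimensions.

\begin{theorem}\label{T:ex}
Let $n\geq2$, and let $(S,J)$ be admissible. Then there exists $T>0$ such that \eqref{BR} has a smooth solution on $(-T,T)$. It extends holomorphically to the disc $|t|<T$, with values in $C^k(S)$ for all~$k$.
\end{theorem}

The next statement compares admissibility with analyticity.

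\begin{corollary}\label{C:ex}
\leavevmode
\begin{enumerate}
\item The non-analytic curve $z(0,\alpha)=(1+e^{-1/\sin^2\alpha})e^{i\alpha}$ with $\gamma=\sin\alpha$ has a smooth evolution on some interval $(-T,T)$.
\item Every closed subset of the unit circle is the zero set of a smooth strength for which there is a smooth solution on some interval $(-T,T)$. In every dimension, there is such a solution whose initial vorticity has a closed hemisphere as its support.
\item The unit circle $z(0,\alpha)=e^{i\alpha}$ with the smooth strength
\[
 \gamma(\alpha)=\Bigl(1+\tfrac12e^{-1/\sin^2\alpha}\cos\bigl(1/\sin^4\alpha\bigr)\Bigr)\sin\alpha,
\]
which is analytic away from its two simple zeros, has no smooth evolution on $[0,T)$ for any $T>0$.
\end{enumerate}
\end{corollary}

\section{Function spaces}
\subsection{H\"older norms}
Let $\Pi_p$ be the orthogonal projection onto $T_pS$. The vector fields $V_i=\Pi e_i$, where $i=1,\dots,n$, span each tangent space. For a word $I=(i_1,\dots,i_k)$, we write $V^I=V_{i_1}\cdots V_{i_k}$ and $|I|=k$. We set
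\[
 \|f\|_k=\max_{|I|\leq k}\|V^If\|_{C^{1/2}(S)},\qquad
 \langle f\rangle_k=\max_{l}\max_{|I|=k+1}\|J_lV^If\|_{0},
\]
taking the maximum over the components if $f$ is a vector. The first quantity is a norm on $C^{k,1/2}(S)$, and $\|fg\|_0\leq\|f\|_0\|g\|_0$. The second one measures one more derivative, weighted by the jump.

\subsection{Holomorphic families}
For $\tau\in\CC^N$, let $|\tau|$ be the largest modulus of its entries, and let $D_\rho=\{|\tau|<\rho\}$. A \emph{holomorphic family} is a map from an open set of complex parameters to $C^\infty(S)$ that is holomorphic with values in every $C^{k,1/2}(S)$. The following lemma allows us to check this property pointwise.

\begin{lemma}\label{L:sm}
Let $f(\tau,p)$ be bounded on $D_{2\rho}\times S$, holomorphic in $\tau$ for each $p$, and smooth on $(D_{2\rho}\cap\R^N)\times S$. Then $f$ is a holomorphic family on~$D_\rho$.
\end{lemma}

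\begin{proof}
The Taylor coefficients of $f$ at $\tau=0$ are smooth in $p$, so $f$ is continuous. In a chart, with a cutoff $\chi$, let $g_\xi(\tau)=\int f(\tau,x)\chi(x)e^{-ix\cdot\xi}\,dx$. Then $|g_\xi|\leq C$ on $D_{2\rho}$, and $|g_\xi|\leq C_m(1+|\xi|)^{-m}$ on $[-\rho,\rho]^N$ for every~$m$. The two-constants theorem, applied in one variable at a time, gives $\theta>0$, independent of $m$ and $\xi$, such that $|g_\xi|\leq C_m'(1+|\xi|)^{-\theta m}$ on~$D_\rho$. The claim follows by Fourier inversion.
\end{proof}

\subsection{The weighted norms}
Given $0<\rho\leq1$ and $\beta>0$, we define
\[
 \kappa(t,\tau)=\rho-|\tau|-\beta|t|,\qquad \Delta=\{(t,\tau)\in\CC\times\CC^N:\kappa(t,\tau)>0\}.
\]
For a holomorphic family $f$ on $\Delta$ and $q\geq 0$, let $|f|_{k,q}=\sup_\Delta\kappa^q\|f\|_k$. Since $\kappa\leq1$, this quantity is nonincreasing in~$q$. If $q>0$ and $\partial_\tau$ denotes any first derivative in $\tau$, then
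\begin{equation}\label{Nag}
\begin{gathered}
 |\partial_\tau f|_{k,q+1}\leq e(q+1)|f|_{k,q},\\
 \Bigl|\int_0^tf\,ds\Bigr|_{k,q}\leq\frac{|f|_{k,q+1}}{\beta q},\qquad
 \Bigl|\int_0^tf\,ds\Bigr|_{k,0}\leq\frac{2|f|_{k,1/2}}{\beta}.
\end{gathered}
\end{equation}
The first inequality is the Cauchy estimate on a disc of radius $\kappa/(q+1)$. The other two follow by integrating along the segment from $0$ to~$t$.

\section{The analytic estimates}\label{S:est}
In this section, we state the estimates on the complexified sheet and on the Birkhoff--Rott operator. They are proven in Section~\ref{S:proofs}.

\subsection{The complexified sheet}
Near $p$, the hypersurface is a graph over its tangent plane. Let $\Phi_p(v)\in S$ be the corresponding chart, so that $\Phi_p(0)=p$ and $\Pi_p(\Phi_p(v)-p)=v$. It is defined for $v\in T_pS$ in a ball of fixed radius and is smooth in $(p,v)$.

\begin{lemma}\label{L:graph}
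If $(S,J)$ is admissible, then there are $c,C>0$ such that, whenever $J(p)\neq0$, the maps $\Phi_p$ and $J\circ\Phi_p$ extend holomorphically to the complex ball $|v|<c|J(p)|$, with first derivatives bounded by~$C$.
\end{lemma}

For a small real $n\times n$ matrix $\tau$, we define
\begin{equation}\label{psi}
 \psi_\tau(p)=\Phi_p\bigl(\Pi_p\,\tau J(p)\bigr).
\end{equation}
This map is $C^1$-close to the identity, and hence it is an orientation-preserving diffeomorphism of~$S$.

\begin{proposition}\label{P:psi}
Let $(S,J)$ be admissible. Then there is $\rho_0>0$ with the following properties.
\begin{enumerate}
\item The map $\psi_\tau$ extends to a holomorphic family on a neighborhood of $\overline{D_{\rho_0}}\subset\CC^{n\times n}$. On the same set, there is a holomorphic family of matrices $M_\tau$ such that $J\circ\psi_\tau=M_\tau J$ for real~$\tau$.
\item Let $Z$ be a holomorphic family on $D_r$, where $r\leq\rho_0$, such that
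\begin{equation}\label{comp}
 Z(\tau)=Z(0)\circ\psi_\tau\quad\text{for real }\tau.
\end{equation}
Then, at every $\tau\in D_r$ and with $C_k$ independent of $Z$ and $r$,
\begin{equation}\label{Cau}
 \langle Z\rangle_k\leq2\max_{i,l}\|\partial_{\tau_{il}}Z\|_k+C_k\|Z\|_k.
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{The Birkhoff--Rott operator}
Writing $|x|^n=(x\cdot x)^{n/2}$, we extend $K$ holomorphically to the cone $|\operatorname{Im}x|<|\operatorname{Re}x|$. For an admissible datum, we set
\[
 \eta_\tau=\sum_l(M_\tau J)_l\,d(\psi_\tau)_l,\qquad N(\tau,Z)=B(Z,\eta_\tau).
\]
Note that $\eta_\tau=\psi_\tau^*\eta$ for real~$\tau$. It is essential in the next statement that $A_0$ does not depend on~$k$.

\begin{proposition}\label{P:BR}
There are constants $\delta,A_0,C_k>0$ such that the following holds for $\tau\in D_{\rho_0}$ and smooth $Z\colon S\to\CC^n$ with $\|Z-\id\|_2\leq\delta$. We have
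\begin{equation}\label{arc}
 |Z(p)-Z(p')-(p-p')|\leq\tfrac14|p-p'|,
\end{equation}
the function $N(\tau,Z)$ is smooth, and
\begin{align}
 \|N(\tau,Z)\|_2&\leq A_0\bigl(1+\langle Z\rangle_2\bigr),\label{N2}\\
 \|N(\tau,Z)\|_k&\leq A_0\langle Z\rangle_k+C_k\|Z\|_k+C_k(1+\|Z\|_{k-1})^k,\qquad k\geq3.\label{Nk}
\end{align}
Moreover, $N$ takes holomorphic families of such maps to holomorphic families, and it is Lipschitz in $Z$, on bounded sets, from the norm $\|\cdot\|_{k+1}$ to the norm $\|\cdot\|_k$. Finally, if $\tau$ is real and also $\|Z\circ\psi_\tau-\id\|_2\leq\delta$, then
\begin{equation}\label{equiv}
 N(\tau,Z\circ\psi_\tau)=N(0,Z)\circ\psi_\tau.
\end{equation}
\end{proposition}

In the plane, we also need a statement in Sobolev spaces. For a curve $Z\colon\TT\to\CC$, let
\[
 \cC(Z)f(\alpha)=\frac1{2\pi i}\pv\int_\TT\frac{f(\alpha')Z_\alpha(\alpha')}{Z(\alpha)-Z(\alpha')}\,d\alpha',
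\]
so that the right side of \eqref{BR2} is $\cC(z)(\gamma/z_\alpha)$.

\begin{lemma}\label{L:C}
Every smooth embedding of $\TT$ into $\CC$ is the center of a ball in $H^2(\TT;\CC)$ on which the maps $Z\mapsto1/Z_\alpha\in H^1$ and $Z\mapsto\cC(Z)\in\mathcal L(H^2)$ are bounded and holomorphic.
\end{lemma}

\section{The linearized problem}\label{S:lin}
In this section, $n=2$ and $\gamma$ is an arbitrary smooth real function. We regard $L^2(\TT;\CC)$ as a real Hilbert space, with the inner product $(v,w)=\operatorname{Re}\int v\bar w$ and the norm~$\|\cdot\|$.

Let $z$ and $\tilde z$ be smooth families of embeddings on a compact time interval, and define
\begin{equation}\label{L}
 Lw=-\frac1{2\pi i}\pv\int_\TT\frac{\gamma(\alpha')\,(w(\alpha)-w(\alpha'))}{(z(\alpha)-z(\alpha'))(\tilde z(\alpha)-\tilde z(\alpha'))}\,d\alpha'.
\end{equation}
Then $L(\tilde z-z)$ is the difference of the right sides of \eqref{BR2} for $\tilde z$ and~$z$. For $\tilde z=z$, the operator $L$ is the linearization at~$z$.

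\begin{lemma}\label{L:A}
We have $\overline{Lw}=Aw+Rw$, where the real-linear operators $A(t)$ and $R(t)$ have the following properties, uniformly in~$t$. The operator $R$ is bounded on every $H^k$, the operator $A$ is symmetric on smooth functions, the commutator $[\partial_\alpha^k,A]$ is bounded from $H^k$ to $L^2$, and
\begin{equation}\label{At}
 \|(\partial_tA)w\|+\|\gamma w_\alpha\|\leq C\bigl(\|Aw\|+\|w\|\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=2\sin((\alpha-\alpha')/2)$. The factor multiplying $w(\alpha)-w(\alpha')$ in the integrand of \eqref{L} is $m/\sigma^2$, where $m$ is smooth on $\TT^2$ and $m(\alpha,\alpha)=\gamma/(z_\alpha\tilde z_\alpha)$. By Taylor's formula,
\[
 m(\alpha,\alpha')=m(\alpha,\alpha)+m_1(\alpha)\sin(\alpha-\alpha')+m_2(\alpha,\alpha')\sigma^2,
\]
with $m_1$ and $m_2$ smooth. The second term gives a smooth multiple of the Hilbert transform, while the third gives a multiplication operator and an operator with a smooth kernel. The first term gives $\frac i2m(\alpha,\alpha)\Lambda w$, where
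\[
 \Lambda w=|\partial_\alpha|w=\frac1\pi\pv\int_\TT\frac{w(\alpha)-w(\alpha')}{\sigma^2}\,d\alpha'.
\]
The commutator of $\Lambda$ with a smooth function is bounded on every $H^k$. Hence we may take
\[
 Aw=\tfrac12\bigl(a\Lambda\bar w+\Lambda(a\bar w)\bigr),\qquad a=-\frac{i\gamma}{2\,\overline{z_\alpha\tilde z_\alpha}}.
\]
This operator is symmetric because $\int f\Lambda g=\int g\Lambda f$, and the bound on $[\partial_\alpha^k,A]$ follows from the Leibniz rule.

Since $\gamma$ does not depend on time, we have $|\partial_ta|+|\gamma|\leq C|a|$ pointwise. Therefore, $\|(\partial_tA)w\|+\|\gamma\Lambda w\|\leq C(\|Aw\|+\|w\|)$. Finally, if $H$ is the Fourier multiplier with the symbol $i\operatorname{sgn}\xi$, then $\gamma w_\alpha=H(\gamma\Lambda w)+[\gamma,H]\Lambda w$, and $[\gamma,H]$ has a smooth kernel.
\end{proof}

For $\ell>0$, let $Y=L^2((-\ell,\ell);H^2(\TT))$. Let $E$ be the completion of the space of smooth functions on $[-\ell,\ell]\times\TT$ that vanish at $t=\pm\ell$, with respect to the Hilbert norm
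\[
 \|w\|_E=\bigl(\|w_t\|_Y^2+\|\gamma w_\alpha\|_Y^2\bigr)^{1/2}.
\]
The space $E$ embeds continuously into $C([-\ell,\ell];H^2)$. The following estimate takes the place of ellipticity.

\begin{proposition}\label{P:ell}
Let $\tilde z=z$ be defined near $t=0$. If $\ell$ is sufficiently small, then
\[
 \|w\|_E\leq C\|\bar w_t-Lw\|_Y
\]
for all smooth $w$ that vanish at $t=\pm\ell$.
\end{proposition}

\begin{proof}
If $v$ is smooth and vanishes at $t=\pm\ell$, then integrating $\frac{d}{dt}(Av,v)$ gives
\[
 \int_{-\ell}^\ell\|v_t-Av\|^2\,dt=\int_{-\ell}^\ell\Bigl(\|v_t\|^2+\|Av\|^2+\bigl((\partial_tA)v,v\bigr)\Bigr)dt.
\]
By \eqref{At} and Young's inequality,
\[
 \int_{-\ell}^\ell\bigl(\|v_t\|^2+\|\gamma v_\alpha\|^2\bigr)dt\leq C\int_{-\ell}^\ell\bigl(\|v_t-Av\|^2+\|v\|^2\bigr)dt.
\]
We apply this to $v=\partial_\alpha^kw$ for $k=0,1,2$. Using the bounds on $R$ and on the commutators, we get $\|w\|_E\leq C\|\bar w_t-Lw\|_Y+C\|w\|_Y$, with $C$ independent of small~$\ell$. Since $\|w\|_Y\leq2\ell\|w_t\|_Y$, the last term can be absorbed.
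\end{proof}

\begin{proposition}\label{P:uniq}
If $w$ is smooth, satisfies $\bar w_t=Lw$, and vanishes identically at one time, then $w=0$.
\end{proposition}

\begin{proof}
Suppose otherwise. Reversing time if necessary, which preserves the properties in Lemma~\ref{L:A}, we find $t_0<t_1$ such that $w(t_0)=0$ and $w(t)\neq0$ on $(t_0,t_1]$. On this interval, let $\lambda=(Aw,w)/\|w\|^2$ and $g=(A-\lambda)w$. Since $(g,w)=0$ and $w_t=g+\lambda w+Rw$, we have
\[
 \lambda'\|w\|^2=\bigl((\partial_tA)w,w\bigr)+2\|g\|^2+2(g,Rw).
\]
By \eqref{At} and $\|Aw\|\leq\|g\|+|\lambda|\|w\|$, the right side is at least
\[
 2\|g\|^2-C\|g\|\|w\|-C(1+|\lambda|)\|w\|^2.
\]
Thus $\lambda'\geq-C(1+|\lambda|)$. Integrating from $t$ to $t_1$, we see that $\lambda$ is bounded from above on $(t_0,t_1]$. The same is then true of $\frac d{dt}\log\|w\|\leq\lambda+C$. Hence $\|w(t_1)\|\leq C\|w(t)\|$, and letting $t\to t_0$ gives a contradiction.
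\end{proof}

\section{The Birkhoff--Rott equation}
\subsection{Existence: proof of Theorem~\ref{T:ex}}
Fix $0<\rho\leq\min(\rho_0,1)$ such that $\|\psi_\tau-\id\|_2\leq\delta/2$ on~$D_\rho$. On the set $\Delta$, with $\beta$ to be chosen, we consider the sequence
\begin{equation}\label{iter}
 W^0=0,\qquad Z^m(t,\tau)=\psi_\tau+\int_0^tW^m(s,\tau)\,ds,\qquad W^{m+1}=N(\tau,Z^m).
\end{equation}
As long as the preceding iterates satisfy $\|Z^j-\id\|_2\leq\delta$ on $\Delta$, Proposition~\ref{P:BR} shows that $Z^m$ is a holomorphic family on~$\Delta$. By \eqref{equiv} and induction, $Z^m(t,\cdot)$ satisfies \eqref{comp} for each $t$, and so \eqref{Cau} applies to it.

\smallskip
\emph{Step 1: boundedness for $k=2$.}
Suppose that $|W^m|_{2,1/2}\leq R_2$. By \eqref{Nag},
\[
 |Z^m-\id|_{2,0}\leq\frac\delta2+\frac{2R_2}\beta,\qquad
 |\partial_\tau Z^m|_{2,1/2}\leq C+\frac{3eR_2}\beta.
\]
If $\beta\geq4R_2/\delta$, then $W^{m+1}$ is defined. Moreover, \eqref{N2} and \eqref{Cau} give
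\[
 |W^{m+1}|_{2,1/2}\leq A_1\Bigl(1+\frac{R_2}{\beta}\Bigr),
\]
with $A_1$ independent of $m$, $R_2$, and~$\beta$. We now fix
\begin{equation}\label{beta}
 R_2=2A_1,\qquad\beta=\max\{R_2,\ 4R_2/\delta,\ 16eA_0\}.
\end{equation}
By induction, all the iterates are defined and $|W^m|_{2,1/2}\leq R_2$.

\smallskip
\emph{Step 2: boundedness for all $k$.}
We keep $\beta$ fixed and increase the exponent of the weight instead. We claim that for every $k\geq2$ there is $q_k>0$ such that $\sup_m|W^m|_{k,q_k}<\infty$. Step~1 gives this for $k=2$. Let $k\geq3$, assume the claim for $k-1$, and take $q\geq\max(1,kq_{k-1})$.

By \eqref{Nag}, the norms $|Z^m|_{k-1,q_{k-1}}$ are bounded. Hence $\kappa^q(1+\|Z^m\|_{k-1})^k$ is bounded on $\Delta$, uniformly in~$m$. Also by \eqref{Nag},
\[
 |Z^m|_{k,q}\leq C_k+\frac{|W^m|_{k,q}}{\beta q},\qquad
 |\partial_\tau Z^m|_{k,q}\leq C_k+\frac{2e}\beta|W^m|_{k,q}.
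\]
Inserting these bounds in \eqref{Nk} and \eqref{Cau}, we obtain
\[
 |W^{m+1}|_{k,q}\leq\Bigl(\frac{4eA_0}\beta+\frac{C_k'}{\beta q}\Bigr)|W^m|_{k,q}+C_k'',
\]
where $C_k'$ and $C_k''$ do not depend on $m$ or~$q$. By \eqref{beta}, the factor in parentheses is at most $1/2$ for a sufficiently large $q=q_k$. Since $W^0=0$, the claim follows.

\smallskip
\emph{Step 3: convergence.}
Let $T=\rho/\beta$ and $X^m(t)=Z^m(t,0)$. By Step~2, these functions are holomorphic and locally uniformly bounded on $|t|<T$ in every norm $\|\cdot\|_k$. The Lipschitz property of $N$ and induction show that $\|X^{m+1}-X^m\|_k=O(|t|^{m+1})$ as $t\to0$, for all $m$ and~$k$. For $T'<T$, the Schwarz lemma then gives
\[
 \|X^{m+1}(t)-X^m(t)\|_k\leq C(k,T')\bigl(|t|/T'\bigr)^{m+1},\qquad|t|\leq T'.
\]
Thus $X^m$ converges to a holomorphic family $X$ on $|t|<T$, which solves \eqref{BR} because $N(0,\cdot)=B(\cdot,\eta)$. For real $t$, the iterates are real, and $X(t)$ is an embedding by~\eqref{arc}. Theorem~\ref{T:ex} is proven.\qed

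\subsection{Necessity in the plane}
\begin{proposition}\label{P:nec}
Let $z$ be a smooth solution of \eqref{BR2} on a neighborhood of $t=0$. Then its datum at $t=0$ is admissible, and $z$ extends to a holomorphic family near $t=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: the reparametrizations.}
For small real $s$, let $\varphi_s$ be the solution of the transport equation
\begin{equation}\label{phi}
 \partial_s\varphi=\frac{\gamma}{1+2s\gamma'}\,\partial_\alpha\varphi,\qquad\varphi_0(\alpha)=\alpha.
\end{equation}
By the method of characteristics, $\varphi_s$ is a smooth family of diffeomorphisms of~$\TT$. Let $\Gamma$ be a primitive of $\gamma$ on~$\R$. Both $\Gamma\circ\varphi_s$ and $\Gamma+s\gamma^2$ solve the equation in \eqref{phi} with the initial value $\Gamma$, so they coincide. Differentiating in $\alpha$, we get
\begin{equation}\label{pull}
 (\gamma\circ\varphi_s)\,\partial_\alpha\varphi_s=(1+2s\gamma')\gamma.
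\end{equation}
The point of this choice is that the right side of \eqref{pull} and the coefficient in \eqref{phi} are analytic in $s$, although $\gamma$ is only smooth.

Take $\ell$ so small that Proposition~\ref{P:ell} holds and that, for $|t|\leq\ell$, the curve $z(t)$ lies within half the radius of the ball around $z(0)$ given by Lemma~\ref{L:C}. Fix a real $\chi\in C_c^\infty(-\ell,\ell)$ with $\chi(0)=1$. For small real numbers $\mu$ and $\tau$, let
\[
 Z_{\mu,\tau}(t,\alpha)=z\bigl(t+\mu\chi(t),\varphi_{\tau\chi(t)}(\alpha)\bigr).
\]
The function $w_{\mu,\tau}=Z_{\mu,\tau}-z$ is smooth, vanishes near $t=\pm\ell$, and tends to $0$ in $E$ as $(\mu,\tau)\to0$. By \eqref{BR2}, \eqref{phi}, and \eqref{pull}, it solves $\cF(\mu,\tau,w_{\mu,\tau})=0$, where, with $Z=z+w$,
\[
 \cF(\mu,\tau,w)=\bar Z_t-(1+\mu\chi')\,\cC(Z)\Bigl((1+2\tau\chi\gamma')\frac{\gamma}{Z_\alpha}\Bigr)-\frac{\tau\chi'}{1+2\tau\chi\gamma'}\,\gamma\bar Z_\alpha.
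\]

\emph{Step 2: analyticity in the parameters.}
We claim that $\cF$ is real analytic from a neighborhood of the origin in $\R^2\times E$ to~$Y$. For the first and the last terms, this follows from the definition of~$E$. By Lemma~\ref{L:C}, the Taylor series of $\cC(Z)$ and $1/Z_\alpha$ at $Z=z(t)$ converge on a fixed ball, uniformly in~$t$. Hence these two quantities are analytic functions of $w\in E$ with values in $C([-\ell,\ell];\mathcal L(H^2))$ and $C([-\ell,\ell];H^1)$, respectively. Next, we have
\[
 \partial_\alpha\Bigl(\frac\gamma{Z_\alpha}\Bigr)=\frac{2\gamma'}{Z_\alpha}-\frac{\partial_\alpha(\gamma Z_\alpha)}{Z_\alpha^2}.
\]
Since $H^1$ is an algebra and $w\mapsto\gamma Z_\alpha\in Y$ is affine and continuous, the map $w\mapsto\gamma/Z_\alpha\in Y$ is analytic. This proves the claim.

On smooth functions, the derivative $D_w\cF(0,0,0)$ is given by $w\mapsto\bar w_t-Lw$. By Proposition~\ref{P:ell} and density, it is injective with a closed range. As $Y$ is a Hilbert space, it has a bounded left inverse $\Xi\colon Y\to E$. By the analytic implicit function theorem, the equation $\Xi\cF(\mu,\tau,w)=0$ has exactly one small solution for small $(\mu,\tau)$, and this solution is analytic in $(\mu,\tau)$. It must be $w_{\mu,\tau}$. Evaluating at $t=0$, we conclude that
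\begin{equation}\label{an}
 (\mu,\tau)\mapsto z(\mu,\varphi_\tau(\cdot))\in H^2(\TT;\R^2)
\end{equation}
is real analytic near the origin. Setting $\tau=0$ and using Lemma~\ref{L:sm}, we obtain the analyticity in time.

\smallskip
\emph{Step 3: admissibility.}
Set $\mu=0$, and let $x(\tau,\cdot)\in H^2(\TT;\CC^2)$ be the holomorphic extension of \eqref{an} to a disc $|\tau|<r$. Since $H^2\subset C^1$, we may reduce $r$ so that $|x_\alpha|\leq C$, $|x_\alpha\cdot x_\alpha|\geq1/C$, and $|2\tau\gamma'|\leq1/2$. By \eqref{phi} and analytic continuation,
\begin{equation}\label{xt}
 \partial_\tau x=\frac{\gamma\,x_\alpha}{1+2\tau\gamma'}.
\end{equation}
For $p=z(0,\alpha)$ with $\gamma(\alpha)\neq0$, and for $\tau=r\xi$, define
\[
 x_p(\xi)=x(\tau,\alpha),\qquad j_p(\xi)=(1+2\tau\gamma')\,\gamma\,\frac{x_\alpha}{x_\alpha\cdot x_\alpha}\Big|_{(\tau,\alpha)}.
\]
For real $\tau$, the identity \eqref{pull} states that $J(x)\cdot x_\alpha=(1+2\tau\gamma')\gamma$. This gives the property~(1) in Definition~\ref{D:adm}. The properties (2) and (3) follow from \eqref{xt} and the formula for $j_p$, since $|J(p)|$ is comparable to $|\gamma(\alpha)|$.
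\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{T:main}}
The sufficiency is Theorem~\ref{T:ex}. Proposition~\ref{P:nec}, applied after a translation in time, gives the necessity and the assertions about interior times. If $z$ and $\tilde z$ are smooth solutions with the same datum, then $w=\tilde z-z$ satisfies $\bar w_t=Lw$ and $w(0)=0$. Hence $w=0$ by Proposition~\ref{P:uniq}.\qed

\subsection{Proof of Corollary~\ref{C:ex}}
For a planar datum with a parametrization $x(\alpha)\in\R^2$, we have $J=\gamma x'/(x'\cdot x')$. We check Definition~\ref{D:adm} at $p=x(\alpha_0)$ by substituting $\alpha=\alpha_0+c|\gamma(\alpha_0)|\xi$, with $c>0$ small. It is enough that $x$ and $\gamma$ be holomorphic on these discs, that $x'$ and $x''$ be uniformly bounded there, and that $|\gamma(\alpha)|\leq C|\gamma(\alpha_0)|$.

(1) On the discs, $\sin\alpha/\sin\alpha_0$ is close to $1$, and so $\operatorname{Re}(1/\sin^{2}\alpha)\geq1/(2\sin^{2}\alpha_0)$. Thus $e^{-1/\sin^2\alpha}$ and its first two derivatives are uniformly bounded, and the datum is admissible.

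(2) For the empty set, take $\gamma=1$. Otherwise, let $\gamma=0$ on the given set, and on each complementary interval $(a,b)$ let
\[
 \gamma(\alpha)=\exp\Bigl(-\frac1{\alpha-a}-\frac1{b-\alpha}\Bigr).
\]
This function is smooth. If $h$ is the distance from $\alpha_0$ to $\{a,b\}$, then $\gamma(\alpha_0)\leq e^{-1/h}\leq\min(h,h^2)$. On the disc of radius $\gamma(\alpha_0)/2$, the derivative of the exponent is at most $8/h^2$ in modulus. Hence $|\gamma(\alpha)|\leq e^4\gamma(\alpha_0)$, and the datum is admissible.

On the unit sphere of $\R^n$, take $J=g(x_n)V_n$, where $g(s)=e^{-1/s}$ for $s>0$ and $g(s)=0$ otherwise. The form $\eta=g(x_n)\,dx_n$ is closed. On the complex ball $|v|<c|J(p)|$ of the chart $\Phi_p$, the argument just given yields $|g|\leq Cg(p_n)$. Also, $|V_n|\leq|V_n(p)|+C|J(p)|\leq C|V_n(p)|$ there. Thus $|J\circ\Phi_p|\leq C|J(p)|$, and the datum is admissible.

(3) Suppose that $z$ is a smooth solution on $[0,T)$. Since $\gamma(\alpha+\pi)=-\gamma(\alpha)$, the function $-z(-t,\alpha+\pi)$ solves \eqref{BR2} on $(-T,0]$ with the same datum. The equation determines all time derivatives at $t=0$, so the two pieces form a smooth solution on $(-T,T)$. By Theorem~\ref{T:main}, the datum is admissible.

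On the circle, the graph coordinate at $e^{i\alpha_0}$ is $v=\sin(\alpha-\alpha_0)$. Hence, by Lemma~\ref{L:graph}, the function $\gamma$ is bounded on the discs $|\alpha-\alpha_0|<c\alpha_0$, uniformly for small $\alpha_0>0$. For a small fixed $\varepsilon>0$, each disc contains a point with $\sin\alpha=(1+i\varepsilon)\sin\alpha_0$. At this point,
\[
 \bigl|e^{-1/\sin^2\alpha}\cos(1/\sin^4\alpha)\bigr|\geq e^{-C/\alpha_0^{2}}\sinh\bigl(c_\varepsilon/\alpha_0^{4}\bigr),
\]
with $c_\varepsilon>0$. The right side is unbounded as $\alpha_0\to0$, which is a contradiction.\qed

\section{Proofs of the analytic estimates}\label{S:proofs}
\subsection{Proofs of Lemma~\ref{L:graph} and Proposition~\ref{P:psi}}
Let $r=|J(p)|>0$. The holomorphic map $\xi\mapsto r^{-1}\Pi_p(x_p(\xi)-p)$ is bounded by $C_0$ on the unit ball. Since $dx_p(0)$ takes $\R^d$ into $T_pS$, the differential of this map at $0$ has an inverse of norm at most~$C_0$. By the Cauchy estimates and the inverse function theorem, it has a holomorphic inverse $\xi(\cdot)$ on a ball of radius $2c$, where $c>0$ does not depend on~$p$. The inverse is real at real points.

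For real $v$, the point $x_p(\xi(v/r))$ lies on $S$ and has the graph coordinate~$v$. By continuity from $v=0$, it equals $\Phi_p(v)$. Thus $\Phi_p-p$ and $J\circ\Phi_p$ extend holomorphically to $|v|<2cr$, where they are bounded by~$C_0r$. The Cauchy estimate now gives Lemma~\ref{L:graph}.

To prove the part~(1) of Proposition~\ref{P:psi}, we define
\[
 M_\tau(p)=\mathrm{Id}+\int_0^1d(J\circ\Phi_p)\bigl(s\,\Pi_p\tau J(p)\bigr)\,ds\;\Pi_p\tau.
\]
For small real $\tau$, both $\psi_\tau(p)$ and $M_\tau(p)$ are smooth in $(\tau,p)$, and $J\circ\psi_\tau=M_\tau J$. If $J(p)=0$, they are affine in~$\tau$. If $J(p)\neq0$, then $|\Pi_p\tau J(p)|\leq n|\tau||J(p)|$, and Lemma~\ref{L:graph} extends them holomorphically to $|\tau|<c/n$, with bounds independent of~$p$. By Lemma~\ref{L:sm}, they are holomorphic families near $\tau=0$.

For the part~(2), note that $\Pi_p\,d\psi_\tau(p)$ is an endomorphism of the complexified tangent space that equals the identity at $\tau=0$. For small $\tau$, we may therefore write
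\[
 (\Pi\,d\psi_\tau)^{-1}V_i=V_i+\sum_jb_{ij}(\tau)V_j,
\]
where $b_{ij}$ is the $j$-th component of the tangent field $(\Pi\,d\psi_\tau)^{-1}V_i-V_i$. These are holomorphic families with $b_{ij}(0)=0$. We choose $\rho_0$ so that $\sum_j\|b_{ij}\|_0\leq1/2$ on~$D_{\rho_0}$.

For real $\tau$, the vector $\partial_{\tau_{il}}\psi_\tau(p)$ is tangent to $S$ at $\psi_\tau(p)$, so it equals $d\psi_\tau(p)\zeta$ for some $\zeta\in T_pS$. By \eqref{psi}, its projection onto $T_pS$ is $J_lV_i$. Hence $\zeta=J_l(\Pi\,d\psi_\tau)^{-1}V_i$, and \eqref{comp} gives
\[
 \partial_{\tau_{il}}Z=J_lV_iZ+\sum_jb_{ij}J_lV_jZ.
\]
By analytic continuation, this identity holds on~$D_r$. We apply $V^I$ to it, with $|I|=k$. The terms in which a derivative falls on $J_l$ or $b_{ij}$ are bounded by $C_k\|Z\|_k$. Therefore,
\[
 \|J_lV^IV_iZ\|_0\leq\|\partial_{\tau_{il}}Z\|_k+\tfrac12\langle Z\rangle_k+C_k\|Z\|_k,
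\]
and taking the maximum yields~\eqref{Cau}.\qed

\subsection{The singular integrals}
For a component of $K$, which we again denote by $K$, let
\[
 \cT(Z)f(p)=\pv\int_SK\bigl(Z(p)-Z(p')\bigr)f(p')\,dS(p').
\]
The next lemma is the classical H\"older estimate for singular integrals. We include the proof since $Z$ is complex.

\begin{lemma}\label{L:T}
There is $\delta>0$ such that \eqref{arc} holds on the ball $U=\{\|Z-\id\|_1<2\delta\}$ of $C^{1,1/2}(S;\CC^n)$, and $\cT\colon U\to\mathcal L(C^{1/2}(S))$ is bounded and holomorphic. If $\varphi$ is a smooth diffeomorphism of $S$ and $Z,Z\circ\varphi\in U$, then
\begin{equation}\label{cv}
 (\cT(Z)f)\circ\varphi=\cT(Z\circ\varphi)\bigl((f\circ\varphi)\operatorname{Jac}\varphi\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The intrinsic and the Euclidean distances on $S$ are comparable, which gives \eqref{arc} for small~$\delta$. Then $Z(p)-Z(p')$ stays in a closed subcone of the domain of $K$, on which $K$ is odd and homogeneous of degree~$-d$.

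Let $\|f\|_0\leq1$. By a partition of unity, we may assume that $f$ is supported in a small coordinate ball. Away from this ball, $\cT(Z)f$ is Lipschitz. Near it, we use coordinates $x,y\in\R^d$, absorb the area element into $f$, and set
\[
 k(x,y)=K(Z(x)-Z(y))f(y),\qquad k_{x_0}(v)=K\bigl(dZ(x_0)v\bigr)f(x_0).
\]
Since $dZ$ and $f$ are bounded in $C^{1/2}$, we have
\begin{align}
 |k(x,y)-k_x(x-y)|&\leq C|x-y|^{1/2-d},\label{k1}\\
 |k_x(v)-k_{x_0}(v)|&\leq C|x-x_0|^{1/2}|v|^{-d},\label{k2}\\
 \bigl|\nabla_x\bigl(k(x,y)-k_{x_0}(x-y)\bigr)\bigr|&\leq C|x-y|^{-1/2-d}\quad\text{if }|x-x_0|\leq|x-y|.\label{k3}
\end{align}
As $k_x$ is odd, \eqref{k1} shows that the principal value converges uniformly and is bounded. It also shows that the limit is unchanged if the excised balls of radius $\varepsilon$ are replaced by their images under a diffeomorphism, since these differ from ellipsoids centered at the singularity by sets of measure $O(\varepsilon^{d+1})$. This gives~\eqref{cv}.

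Let $\chi$ be a fixed cutoff that equals $1$ on a larger coordinate ball, and let $h=|x_1-x_0|$ be small. The function $x\mapsto\pv\int k_{x_0}(x-y)\chi(y)\,dy$ is Lipschitz, uniformly in~$x_0$. It remains to compare the values at $x=x_0$ and $x=x_1$ of
\[
 \pv\int\bigl(k(x,y)-k_{x_0}(x-y)\bigr)\chi(y)\,dy.
\]
By \eqref{k3}, the region $|y-x_0|>2h$ contributes $O(h^{1/2})$ to the difference. In the region $|y-x_0|<2h$, we use \eqref{k1} to replace $k(x_j,y)$ by $k_{x_j}(x_j-y)$, with an error $O(h^{1/2})$. For $j=0$, nothing is left. For $j=1$, the remaining kernel is odd, so its principal value over $|y-x_1|<h$ vanishes. The rest of the region contributes $O(h^{1/2})$ by~\eqref{k2}. Hence $\cT$ is bounded on~$U$.

For fixed $f$ and $p$, the function $Z\mapsto\cT(Z)f(p)$ is a uniform limit of holomorphic functions. Together with the uniform bound, the Cauchy formula then shows that $\cT$ is holomorphic in the operator norm.
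\end{proof}

\subsection{Proof of Proposition~\ref{P:BR}}
We take $\delta$ from Lemma~\ref{L:T}. The identity \eqref{equiv} follows from \eqref{cv} and $\eta_\tau=\psi_\tau^*\eta$. By the Cauchy estimates, the Fr\'echet derivatives of $\cT$ satisfy
\begin{equation}\label{multi}
 \bigl\|\cT^{(m)}(Z)[G_1,\dots,G_m]f\bigr\|_0\leq C_m\|G_1\|_1\cdots\|G_m\|_1\|f\|_0
\end{equation}
when $\|Z-\id\|_1\leq\delta$. We differentiate \eqref{cv} $m$ times in $Z$, take for $\varphi$ the flow of $V=V_i$, and differentiate along the flow. For smooth arguments, this gives the Leibniz rule
\begin{equation}\label{Leib}
\begin{split}
 V\bigl(\cT^{(m)}[G_1,\dots,G_m]f\bigr)
 &=\cT^{(m+1)}[VZ,G_1,\dots,G_m]f\\
 &\quad+\sum_{j=1}^m\cT^{(m)}[G_1,\dots,VG_j,\dots,G_m]f\\
 &\quad+\cT^{(m)}[G_1,\dots,G_m](Vf+f\dv V),
\end{split}
\end{equation}
where all the derivatives of $\cT$ are evaluated at~$Z$.

For $m=1$, we need a better bound than \eqref{multi}. We have
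\[
 \cT'[G]f(p)=\pv\int_S\nabla K\bigl(Z(p)-Z(p')\bigr)\cdot\bigl(G(p)-G(p')\bigr)f(p')\,dS(p'),
\]
and
\[
 \bigl(G(p)-G(p')\bigr)f(p')=(fG)(p)-(fG)(p')-G(p)\bigl(f(p)-f(p')\bigr).
\]
Therefore, $\cT'[G]f=\cT'[fG]1-\sum_l(G\cdot e_l)\,\cT'[fe_l]1$, and \eqref{multi} gives
\begin{equation}\label{key}
 \|\cT'[G]f\|_0\leq C\max_i\|fV_iG\|_0+C\|f\|_1\|G\|_0.
\end{equation}
Thus the derivative of $G$ enters only after multiplication by~$f$.

By the definition of $\eta_\tau$, each component of $N(\tau,Z)$ is a sum of $n$ terms of the form $\cT(Z)F$, with
\[
 F=\sum_lJ_l\,P_l(V_1Z,\dots,V_nZ).
\]
Here $P_l$ is a polynomial whose coefficients are holomorphic families near $\overline{D_{\rho_0}}$; it has degree zero if $n=2$. Since $\|Z\|_2$ is bounded, so are $\|P_l\|_1$ and~$\|F\|_1$.

Let $k\geq2$ and $|I|\leq k$. By \eqref{Leib}, the function $V^I(\cT(Z)F)$ is a finite sum of terms
\begin{equation}\label{term}
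 \cT^{(m)}\bigl[V^{I_1}Z,\dots,V^{I_m}Z\bigr]\Bigl(\tilde P\prod_{s=m+1}^{r}V^{I_s}V_{i_s}Z_{j_s}\Bigr).
\end{equation}
The words $I_s$ are nonempty and have total length at most $k$, and $\tilde P$ is a polynomial in $V_1Z,\dots,V_nZ$ with coefficients of the same kind as before. This representation and Lemma~\ref{L:T} give the assertions on smoothness, holomorphy, and the Lipschitz property. By \eqref{multi}, the $C^{1/2}$ norm of \eqref{term} is at most $C_k\prod_{s=1}^r\|Z\|_{|I_s|+1}$. We distinguish three cases.

If all the words have length at most $k-2$, then this product is bounded by $C_k(1+\|Z\|_{k-1})^k$.

If the longest word has length $k-1$, then there is at most one other word, and it has length one. Since $\|Z\|_2$ is bounded, the product is at most $C_k\|Z\|_k$.

If a word has length $k$, then all the derivatives have fallen on a single copy of~$Z$. The sum of such terms is exactly
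\[
 \cT'[V^IZ]F+\cT(Z)\Bigl(\sum_{l,i,j}\frac{\partial P_l}{\partial(V_iZ_j)}\,J_l\,V^IV_iZ_j\Bigr).
\]
The second term is bounded by $C\langle Z\rangle_k$. By \eqref{key} and the form of $F$, the first is bounded by $C\langle Z\rangle_k+C\|Z\|_k$. Neither constant depends on~$k$.

Adding the three cases, we obtain \eqref{Nk}. For $k=2$, we obtain \eqref{N2}, since $\|Z\|_2$ is bounded.\qed

\subsection{Proof of Lemma~\ref{L:C}}
The statement on $1/Z_\alpha$ holds because $H^1$ is a Banach algebra. Let
\[
 Q(\alpha,\alpha')=\frac{Z(\alpha)-Z(\alpha')}{e^{i\alpha}-e^{i\alpha'}}.
\]
Near the diagonal, $Q$ is a smooth multiple of $\int_0^1Z_\alpha(\alpha'+s(\alpha-\alpha'))\,ds$. Hence $Z\mapsto Q$ is a bounded linear map from $H^2$ to $C(\TT^2)\cap H^1(\TT^2)$. On a small ball around an embedding, $|Q|$ is bounded from below by a positive constant.

The operator $\cC(e^{i\alpha})$ is a bounded Fourier multiplier, and $\cC(Z)-\cC(e^{i\alpha})$ has the kernel $-(2\pi i)^{-1}\partial_{\alpha'}Q/Q\in L^2(\TT^2)$. Therefore, $\cC$ is bounded and holomorphic with values in $\mathcal L(L^2)$. Next, the Cauchy integral commutes with complex differentiation along the curve, that is,
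\[
 \partial_\alpha\,\cC(Z)f=Z_\alpha\,\cC(Z)\bigl(f_\alpha/Z_\alpha\bigr).
\]
This holds for smooth $Z$ and $f$, and by density for $Z\in H^2$ and $f\in H^1$. Multiplication by $Z_\alpha^{\pm1}$ is bounded and holomorphic on both $L^2$ and~$H^1$. Applying the identity twice, we obtain the claim first in $\mathcal L(H^1)$ and then in $\mathcal L(H^2)$.\qed

\section{Conclusions}
We have shown that the analyticity needed to evolve a smooth planar vortex sheet is set, point by point, by its strength. A radius proportional to $|J|$, with uniform bounds, is both necessary and sufficient for existence on an open time interval, and the resulting sheet is unique. The same condition gives existence in all dimensions. The two directions rest on the same fact: the Birkhoff--Rott operator loses the degenerate derivative $J\nabla$, and, in the plane, the linearized evolution operator controls that derivative.

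Several questions remain. Our characterization concerns intervals $(-T,T)$. The set of data with only a forward solution is larger, as the constructions in~\cite{DR,Wu06} indicate, and we have not described it. The part of Wu's question that concerns rough sheets or unbounded strengths is not addressed here. Finally, we have no converse to Theorem~\ref{T:ex} for $n\geq3$, and a purely local one is impossible. Indeed, for any smooth domain $\Omega\subset\R^2$, the field $(0,0,\mathbf 1_\Omega(x_1,x_2))$ is a steady, noncompact vortex sheet with $|J|=1$.

\begin{thebibliography}{99}
\small
\bibitem{AN} S.~Agmon and L.~Nirenberg. Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space. {\em Comm. Pure Appl. Math.}, 20:207--229, 1967.

\bibitem{Ang} S.~B. Angenent. Nonlinear analytic semiflows. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.

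\bibitem{Asa} K.~Asano. A note on the abstract Cauchy--Kowalewski theorem. {\em Proc. Japan Acad. Ser. A}, 64:102--105, 1988.

\bibitem{BL} C.~Bardos and D.~Lannes. Mathematics for 2d interfaces. arXiv:1005.5329.

\bibitem{Bir} G.~Birkhoff. Helmholtz and Taylor instability. {\em Proc. Sympos. Appl. Math.}, 13:55--76, 1962.

\bibitem{CO} R.~E. Caflisch and O.~F. Orellana. Singular solutions and ill-posedness for the evolution of vortex sheets. {\em SIAM J. Math. Anal.}, 20:293--307, 1989.

\bibitem{CCG} A.~Castro, D.~C\'ordoba, and F.~Gancedo. A naive parametrization for the vortex-sheet problem. arXiv:0810.0731.

\bibitem{Del} J.-M. Delort. Existence de nappes de tourbillon en dimension deux. {\em J. Amer. Math. Soc.}, 4:553--586, 1991.

\bibitem{DW} J.~Demmel and E.~Wiedemann. Existence of vortex sheets without distinguished sign. arXiv:2612.48557.

\bibitem{DR} J.~Duchon and R.~Robert. Global vortex sheet solutions of Euler equations in the plane. {\em J. Differential Equations}, 73:215--224, 1988.

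\bibitem{Ebi} D.~G. Ebin. Ill-posedness of the Rayleigh--Taylor and Helmholtz problems for incompressible fluids. {\em Comm. Partial Differential Equations}, 13:1265--1295, 1988.

\bibitem{EFM} A.~Enciso, A.~J. Fern\'andez, and D.~Meyer. Vortex-sheet desingularization for three-dimensional ideal fluids. arXiv:2607.19233.

\bibitem{EPS} J.~Escher, J.~Pr\"uss, and G.~Simonett. A new approach to the regularity of solutions for parabolic equations. In {\em Evolution Equations}, Lecture Notes in Pure and Appl. Math. 234, pages 167--190. Dekker, 2003.

\bibitem{KL} V.~Kamotski and G.~Lebeau. On 2D Rayleigh--Taylor instabilities. {\em Asymptot. Anal.}, 42:1--27, 2005.

\bibitem{KLS} I.~Kukavica, M.~C. Lombardo, and M.~Sammartino. On the local analyticity for the Euler equations. arXiv:2502.00427.

\bibitem{Leb} G.~Lebeau. R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d. {\em ESAIM Control Optim. Calc. Var.}, 8:801--825, 2002.

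\bibitem{Li} S.~Li. Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign. arXiv:2611.39779.

\bibitem{LNS} M.~C. Lopes Filho, H.~J. Nussenzveig Lopes, and S.~Schochet. A criterion for the equivalence of the Birkhoff--Rott and Euler descriptions of vortex sheet evolution. {\em Trans. Amer. Math. Soc.}, 359:4125--4142, 2007.

\bibitem{MS} F.~Mengual and L.~Sz\'ekelyhidi, Jr. Dissipative Euler flows for vortex sheet initial data without distinguished sign. arXiv:2005.08333.

\bibitem{SC} M.~Sammartino and R.~E. Caflisch. Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space. I. {\em Comm. Math. Phys.}, 192:433--461, 1998.

\bibitem{Shi} J.~Shi. The regularity of the solutions to the Muskat equation: the degenerate regularity near the turnover points. arXiv:2310.14531.

\bibitem{SSBF} C.~Sulem, P.-L. Sulem, C.~Bardos, and U.~Frisch. Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability. {\em Comm. Math. Phys.}, 80:485--516, 1981.

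\bibitem{Wal} W.~Walter. An elementary proof of the Cauchy--Kowalevsky theorem. {\em Amer. Math. Monthly}, 92:115--126, 1985.

\bibitem{Wu02} S.~Wu. Recent progress in mathematical analysis of vortex sheets. In {\em Proceedings of the International Congress of Mathematicians (Beijing, 2002)}, Vol.~III, pages 233--242. arXiv:math/0304399.

\bibitem{Wu06} S.~Wu. Mathematical analysis of vortex sheets. {\em Comm. Pure Appl. Math.}, 59:1065--1206, 2006.
\end{thebibliography}
\end{document}
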